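\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Gradient bounds and boundary gradient continuity]{Global gradient bounds and boundary gradient continuity for the parabolic $p$-Laplacian system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic $p$-Laplacian system with non-zero Cauchy--Dirichlet data. For every $p>1$, and under Dini conditions on the domain and the data, we prove that the spatial gradient is bounded in the whole cylinder. This holds for asymptotically regular systems as well. For H\"older data we show that the gradient is H\"older continuous up to the lateral boundary if $p$ belongs to an explicit interval around $2$. The interval contains $[\frac43,\infty)$ in two dimensions and $[\frac75,\frac{21}5]$ in three. For all $n$ and $p$, the gradient extends continuously to almost every lateral boundary point.
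\end{abstract}
\maketitle

\section{Introduction}

Solutions of the parabolic $p$-Laplacian system
\begin{equation}\label{plap}
\partial_tu-\Div\big(|Du|^{p-2}Du\big)=0
\end{equation}
have a H\"older continuous gradient in the interior. This goes back to Uhlenbeck \cite{U} in the stationary case and to DiBenedetto \& Friedman \cite{DF} for $p>\frac{2n}{n+2}$. For bounded solutions it holds for all $p>1$, see \cite{BDGLS}.

At the boundary, the same regularity is known for single equations (Lieberman \cite{L}) and for systems with zero Dirichlet data (Chen \& DiBenedetto \cite{CD}, Hamburger \cite{H}; see also \cite{BCDS}, and \cite{BDLS} for gradient bounds in convex domains). The first case rests on comparison principles and the second on reflection. Neither tool is available for systems with general data. There, Foss \cite{F} proved Lipschitz regularity in the elliptic setting. B\"ogelein \cite{B} proved that solutions of \eqref{plap} satisfy $Du\in L^\infty(\Omega\times(\eps,T))$ if $p\ge2$ and the domain and the data are of class $C^{1,\beta}$. For $\frac{2n}{n+2}<p<2$, global $L^q$-estimates with $q<\infty$ are available \cite{BBKOS}. To our knowledge, boundedness of $Du$ for $p<2$ and its continuity at the lateral boundary have remained open for general data.

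For smooth data our results take the following form.

\begin{theorem}
Let $p>1$, let $\Omega\subset\R^n$ be a bounded smooth domain, and let $u$ be the weak solution of \eqref{plap} in $\Omega\times(0,T)$ with smooth Cauchy--Dirichlet data. Then:
\begin{itemize}
\item[(i)] $Du$ is bounded in $\Omega\times(0,T)$.
\item[(ii)] $Du$ extends continuously to almost every point of $\partial\Omega\times(0,T)$.
\item[(iii)] $Du$ is H\"older continuous on $\overline\Omega\times[\tau,T]$ for all $\tau>0$ in each of the cases
\[
n=2,\ p\ge\tfrac43;\qquad n=3,\ \tfrac75\le p\le\tfrac{21}5;\qquad n\le7,\ \tfrac32\le p\le3,
\]
and for any $n$ when $p$ lies in an explicit open interval containing $2$.
\end{itemize}
\end{theorem}

Like the theorem of \cite{B}, part (i) extends to systems that approach \eqref{plap} only for large gradients. Such problems were introduced by Chipot \& Evans \cite{CE}; Strong \cite{St} gives sharp interior results for minimizers for all $p>1$.

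One would like to have (iii) for all $n$ and $p$. We do not prove this. Section \ref{sec:cont} reduces it to a Liouville theorem in the half-space, and the restriction on $p$ enters only through that theorem.

\section{Statement of the results}

Let $n\ge2$, $N\ge1$, $p>1$, $p'=\frac p{p-1}$ and $b(\xi):=|\xi|^{p-2}\xi$. For a bounded domain $\Omega\subset\R^n$ we consider
\begin{equation}\label{CD}
\partial_tu-\Div a(Du)=0\ \text{ in }\Omega_T:=\Omega\times(0,T),\qquad u=g\ \text{ on }\partial_{\mathcal P}\Omega_T .
\end{equation}
The field $a\colon\R^{Nn}\to\R^{Nn}$ is continuous, is $C^1$ outside some ball, and satisfies
\begin{equation}\label{asymp}
|Da(\xi)-Db(\xi)|=o(|\xi|^{p-2})\qquad\text{as }|\xi|\to\infty .
\end{equation}
A positive factor in front of $b$ can be removed by rescaling time. We fix two exponents:
\[
m:=p,\ \ q:=2\quad\text{if }p\ge2;\qquad m=q\ge2\ \text{ with }\ m>\tfrac{n(2-p)}p\quad\text{if }p<2 .
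\]

Let $\omega$ be a concave modulus of continuity. We assume that $\partial\Omega$ is locally the graph of a $C^1$-function whose gradient has modulus $\omega$. The datum $g\in C^0(\overline{\Omega_T},\R^N)$ has a bounded spatial gradient with $|Dg(x,t)-Dg(y,t)|\le\omega(|x-y|)$, and an integrable time derivative. For a map $f$ and a set $Q$ put
\[
[f]_{Q}:=\Big(\fint_Q\min\{|f|^2,|f|^{p'}\}\Big)^{1/2}\ \text{ if }p\ge2,\qquad
[f]_{Q}:=\Big(\fint_Q|f|^m\Big)^{1/m}\ \text{ if }p<2 .
\]
We extend $\partial_tg$ by zero and let $F(r)$ be the supremum of $[r\,\partial_tg]_Q$ over all cylinders $Q=B_r(x)\times(t-r^2,t]$. Our hypothesis on the data is
\begin{equation}\label{Dini}
\mathcal D(\rho):=\int_0^\rho\big(\omega(r)+F(r)\big)\frac{dr}r<\infty\qquad\text{for }\rho>0 .
\end{equation}

\begin{definition}
A weak solution of \eqref{CD} is a map $u\in C^0([0,T];L^2(\Omega,\R^N))$ with $u-g\in L^p(0,T;W^{1,p}_0(\Omega,\R^N))$ and $u(\cdot,0)=g(\cdot,0)$ that solves the system in the sense of distributions.
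\end{definition}

\begin{theorem}\label{thm:lip}
Let $p>1$ and assume \eqref{asymp} and \eqref{Dini}. Then every weak solution of \eqref{CD} satisfies
\[
\|Du\|_{L^\infty(\Omega_T)}\le C\qquad\text{and}\qquad u\in C^{0;1,1/2}(\overline{\Omega_T},\R^N).
\]
The constant depends only on $n,N,p,m,a,\Omega,T,\|Dg\|_\infty,\omega$ and $F$.
\end{theorem}

\begin{remark}
The hypotheses of \cite{B} are $p\ge2$, $\omega(r)\le cr^\beta$ and $\partial_tg\in L^{p',(1-\beta)p'}$. They give $F(r)\le cr^{\beta p'/2}$ and hence \eqref{Dini}. The condition on $F$ also holds for $\partial_tg$ in the Lorentz space $L(n+2,1)$; take $m=n+1$ if $p<2$. The Dini condition on $\omega$ is sharp already for harmonic functions in a half-plane. Indeed, if it fails, Poisson's formula shows that boundary values equal to $\int_0^{|x_1|}\omega$ near $0$ produce an infinite normal derivative.
\end{remark}

The next two theorems concern $a=b$ and H\"older data, that is,
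\begin{equation}\label{Hoelder}
\omega(r)+F(r)\le Lr^\beta\qquad\text{for }0<r\le1\text{ and some }\beta\in(0,1).
\end{equation}
The range of exponents is described by the conditions
\begin{gather}
\frac{2n-1}{n+1}\,(p-2)^2<1+\frac{(p-1)^2}{n-1},\label{C}\\
\frac{|p-2|}p<\frac{2\sqrt{s_o-1}}{s_o},\qquad\text{where }s_o:=n\max\Big\{1,\frac{3-p}{p-1}\Big\}.\label{S}
\end{gather}

\begin{theorem}\label{thm:hoelder}
Let $a=b$ and assume \eqref{Hoelder}, \eqref{C} and \eqref{S}. Then there is $\alpha>0$ such that the solution of \eqref{CD} satisfies $Du\in C^{0;\alpha,\alpha/2}(\overline\Omega\times[\tau,T])$ for every $\tau>0$.

In the elliptic case \eqref{C} alone suffices: if $\partial\Omega$ and $g$ are of class $C^{1,\beta}$, the solution $u\in g+W^{1,p}_0(\Omega,\R^N)$ of $\Div b(Du)=0$ belongs to $C^{1,\alpha}(\overline\Omega,\R^N)$.
\end{theorem}

Both conditions hold in the cases listed in Theorem 1.1\,(iii). Condition \eqref{C} holds for all $p>1$ if $n=2$, and for all $n$ if $|p-2|\le1/\sqrt2$.

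\begin{theorem}\label{thm:ae}
Let $a=b$, $p>1$, and assume \eqref{Hoelder}. There is a set $\Sigma\subset\partial\Omega\times(0,T)$ of parabolic Hausdorff dimension at most $n+2-\min\{2,p\}$ such that $Du$ has a limit at every other point of $\partial\Omega\times(0,T)$.
\end{theorem}

The lateral boundary has parabolic dimension $n+1$, so $\Sigma$ has surface measure zero. For general non-degenerate systems with quadratic growth, almost everywhere boundary regularity is known if $\beta>\frac12$, see \cite{DKM,BDM}. Here $\beta$ is arbitrary.

We briefly describe the proofs. From \cite{B} we take the idea of regarding $g$ as a perturbation when the gradient is large, and the distinction between a degenerate and a non-degenerate regime. As in the work of Kuusi \& Mingione \cite{KM}, we keep the intrinsic geometry fixed during the iteration for the gradient bound. Our excess involves only $u$ and not $Du$. With a suitable weight in the energy estimate, this treats all $p>1$ at once.

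The reduction of boundary regularity to a Liouville property goes back to Giaquinta, Ne\v cas, John \& Star\'a \cite{GNJS}. We prove the Liouville theorem in two steps. First we show that the solution is stationary. For this we compare it with a rescaled copy, in the manner of B\'enilan \& Crandall \cite{BC} (see also \cite{LZ}), and use the angle condition known from $L^s$-dissipativity \cite{CM}. Passing to an elliptic problem through the time derivative is an idea of Ne\v cas \& \v Sver\'ak \cite{NS}. Then we treat stationary solutions by a weighted inequality of the type used by Cordes \cite{Co} and Koshelev \cite{K}.

\section{Notation and auxiliary tools}

\subsection{Notation}
We write $x=(x',x_n)$, $z=(x,t)$, $\Gamma=\{x_n=0\}$ and
\[
Q_{\rho,\lambda}(z_o):=B_\rho(x_o)\times(t_o-\lambda^{2-p}\rho^2,t_o],\qquad Q_r:=Q_{r,1}(0).
\]
A superscript $+$ denotes intersection with $\{x_n>0\}$. A star indicates that a statement covers the following two cases.
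\begin{itemize}
\item In the \emph{boundary case}, $Q_r^*=Q_r^+$ and solutions take linear values $Ax'$ on $\Gamma$. Then $\cL$ is the set of maps $\ell(x)=Ax'+\nu x_n$ with $\nu\in\R^N$.
\item In the \emph{interior case}, $Q_r^*=Q_r$, $A=0$, and $\cL$ consists of all affine maps of $x$.
\end{itemize}
Dyadic radii are the numbers $2^{-j}$, $j\ge0$. All constants may depend on $n,N,p,m$. Test functions involving the solution are justified by Steklov averages.

\subsection{Elementary inequalities}
Put $\varphi(s):=s^2(1+s)^{p-2}$ and $\psi(s):=s^2+s^m$. For $\kappa\le|\xi|\le1/\kappa$ and all $\eta$ we have, with $c=c(\kappa)$,
\begin{equation}\label{alg}
\begin{gathered}
(b(\xi+\eta)-b(\xi))\cdot\eta\ge\varphi(|\eta|)/c,\qquad|b(\xi+\eta)-b(\xi)|\le c\,\varphi(|\eta|)/|\eta|,\\
|b(\xi+\eta)-b(\xi)-Db(\xi)\eta|\le c\,\varphi(|\eta|).
\end{gathered}
\end{equation}
For $s\ge2$ and $k\ge1$, the weight $h=h(|w|):=\min\{\max\{1,|w|\},k\}^{s-2}$ satisfies
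\begin{equation}\label{weight}
\begin{gathered}
b(Dw)\cdot D(hw)\ge h|Dw|^p,\qquad|D(hw)|\le(s-1)h|Dw|,\\
\tfrac1sh|w|^2\le\int_0^{|w|}h(\tau)\tau\,d\tau\le h|w|^2 .
\end{gathered}
\end{equation}
On a cylinder over a ball or a half-ball, the Gagliardo--Nirenberg inequality gives, for $r,s\ge1$,
\begin{equation}\label{GN}
\iint|y|^{s(n+r)/n}\le c\Big(\sup_t\int|y|^r\Big)^{s/n}\iint\big(|Dy|^s+|y|^s\big).
\end{equation}
Finally, let $\partial_tv=\Div X$ on a standard cylinder or half-cylinder of radius $r$. Testing with a fixed bump function in $x$ shows that, for constant matrices $\xi$ and $X_o$,
\begin{equation}\label{osc}
\operatorname{osc}(v-\xi x)\le cr\big(\|Dv-\xi\|_\infty+\|X-X_o\|_\infty\big).
\end{equation}

\subsection{A priori estimates}
We use the interior theory in the following form, see \cite[Theorem 1.1]{BDGLS}.

\begin{proposition}\label{prop:DF}
Let $p>1$ and let $v$ be a weak solution of \eqref{plap} in $Q_1$ with $|v|\le M$. Then $\|Dv\|_{C^{0;\alpha_o,\alpha_o/2}(Q_{1/2})}\le c(M)$, where $\alpha_o=\alpha_o(n,N,p)>0$.
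\end{proposition}

\begin{lemma}\label{lem:reflect}
Let $v$ solve \eqref{plap} in $Q^*_{1/2}$ with $|A|+\int|v|^m\le H$. In the boundary case assume that $A=0$, or that $v-Ax'$ does not depend on $x'$. Then there is $\ell\in\cL$ with
\[
|D\ell|\le c(H)\qquad\text{and}\qquad|v-\ell|\le c(H)\,r^{1+\alpha_1}\ \text{ on }Q_r^*\text{ for }r\le\tfrac18,
\]
where $\alpha_1=\alpha_1(n,N,p)>0$. In particular, a solution of either kind on $\R^n_+\times(-\infty,0]$ with bounded gradient belongs to $\cL$.
\end{lemma}

\begin{proof}
In the boundary case extend $w=v-Ax'$ as an odd function of $x_n$. Under either assumption the $\R^{2N}$-valued map $(Ax',w)$ solves \eqref{plap} in $Q_{1/2}$. So it is enough to consider the interior case.

Test with $hv$ times a cut-off function. By \eqref{weight} and \eqref{GN}, this raises the integrability of $v$ from $\max\{s,s-2+p\}$ to $s-2+p+ps/n$. We may start at $s=q$, and the choice of $m$ makes the exponents grow geometrically. Moser's iteration therefore gives $|v|\le c(H)$ in $Q_{1/4}$. Proposition \ref{prop:DF} and \eqref{osc} now yield the expansion with $\ell(x)=v(0)+Dv(0)x$. For the last assertion apply it to $v(Rx,R^2t)/R$ and let $R\to\infty$.
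\end{proof}

\section{Proof of the global Lipschitz regularity}

\subsection{Transformation to the model situation}
The rescaled problems will have the form
\begin{equation}\label{model}
\partial_tU-\Div\ba(z,DU)=f\quad\text{in }Q_1^*,
\end{equation}
with $U=Ax'$ on $\Gamma$ in the boundary case.

\begin{definition}
Let $\eps\in(0,1]$. A weak solution $U\in L^m(Q_1^*)$ of \eqref{model} is an \emph{$\eps$-solution} if there are numbers $\sigma(r)$ with $\sum_j\sigma(2^{-j})\le\eps$ such that
\begin{gather}
|\ba(z,\eta)-b(\eta)|\le\eps(1+|\eta|)^{p-1},\label{A1}\\
|\ba(z,\xi+\eta)-\ba(z,\xi)-b(\xi+\eta)+b(\xi)|\le\eps(1+|\eta|)^{p-2}|\eta|,\label{A2}\\
\sup_{Q_r^*}|\ba(x,t,\xi)-\ba(0,t,\xi)|+[rf]_{Q_r^*}\le\sigma(r)\label{A3}
\end{gather}
for all $\eta$, all $\xi$ with $\eps\le|\xi|\le1/\eps$, and all dyadic $r$.
\end{definition}

The class of $\eps$-solutions is preserved by $U\mapsto U(rx,r^2t)/r$ for dyadic $r$. In the interior case it is also preserved by adding constants. For $\ell\in\cL$ we define the \emph{excess}
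\[
E(r,\ell):=\Big(\fint_{Q_r^*}\psi\Big(\frac{|U-\ell|}r\Big)\Big)^{1/2}.
\]

Now let $u$ solve \eqref{CD}, and extend $u-g$ by zero to $t\le0$. Let $z_o=(x_o,t_o)$ with $t_o\le T$. If $B_\rho(x_o)\subset\Omega$, put $\Phi(y)=x_o+y$. If $x_o\in\partial\Omega$, choose coordinates in which $x_o=0$ and $\Omega$ is locally $\{x_n>\gamma(x')\}$ with $D\gamma(0)=0$, and put $\Phi(y)=(y',y_n+\gamma(y'))$. Define
\begin{equation}\label{rescale}
U_{\rho,\lambda}(y,s):=\frac{(u-g)(\Phi(\rho y),t)}{\lambda\rho},\qquad t=t_o+\lambda^{2-p}\rho^2s .
\end{equation}
Since $\det D\Phi=1$, this map solves \eqref{model} with $A=0$ and
\[
\ba(y,s,\xi)=a_\lambda(\xi\Psi+G)\Psi^{t},\qquad f=-\lambda^{1-p}\rho\,\partial_tg(\Phi(\rho y),t).
\]
Here $a_\lambda(\xi)=\lambda^{1-p}a(\lambda\xi)$, $\Psi=D\Phi(\rho y)^{-1}$ and $G=\lambda^{-1}Dg(\Phi(\rho y),t)$. For $t\le0$ we put $\ba=b$ and $f=0$ instead. No term arises at $t=0$, because $u-g$ vanishes there.

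\begin{lemma}\label{lem:adm}
For every $\eps>0$ there is $\eps'=\eps'(\eps,a,\Omega)>0$ with the following property. Suppose that
\begin{equation}\label{small}
\begin{gathered}
a=b\ \text{ or }\ \lambda\ge1/\eps',\qquad|Dg|\le\eps'\lambda\ \text{ on }Q_{2\rho,\lambda}(z_o)\cap\Omega_T,\\
\rho+\max\{1,\lambda^{-p}\}\,\mathcal D(4\rho)\le\eps'.
\end{gathered}
\end{equation}
If $U_{\rho,\lambda}\in L^m$, then it is an $\eps$-solution, with
\[
\sigma(r)=c(\eps)\max\{1,\lambda^{-p}\}\big(\omega(2\rho r)+F(2\rho r)\big).
\]
\end{lemma}

\begin{proof}
Integrating \eqref{asymp} along rays gives $|a(\xi)-b(\xi)|=o(|\xi|^{p-1})$. Moreover $|G|+|\Psi-\mathbb I|\le c\eps'$. Hence, as $\eps'\to0$,
\[
(1+|\eta|)^{1-p}|\ba(z,\eta)-b(\eta)|\to0\quad\text{uniformly},
\]
and $D_\eta\ba\to Db$ uniformly for $\eps/2\le|\eta|\le2/\eps$. The first fact gives \eqref{A1}, and also \eqref{A2} for $|\eta|\ge\eps/2$. The second gives \eqref{A2} for $|\eta|\le\eps/2$.

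The fields $a_\lambda$ are uniformly Lipschitz on the relevant annulus, so the first term in \eqref{A3} is at most $c(\eps)(1+1/\lambda)\omega(2\rho r)$. A cylinder $Q_{r,\lambda}$ is either contained in a standard cylinder of radius $r$, or covered by at most $2\lambda^{2-p}$ of them. This gives $[rf]_{Q_r^*}\le c\max\{1,\lambda^{-p}\}F(2\rho r)$. Finally, $F(r)\le cF(r')$ for $r\le r'\le2r$, so the dyadic sum of $\sigma$ is at most $c(\eps)\eps'$.
\end{proof}

\subsection{The non-degenerate regime}
Put $m_1:=q-2+p+pq/n$. The choice of $m$ ensures $m_1>m$.

\begin{lemma}\label{lem:cac}
For $\kappa\in(0,1]$ there are $\eps(\kappa)>0$ and $c(\kappa)$ with the following property. Let $U$ be an $\eps$-solution and let $\ell\in\cL$ satisfy $\kappa\le|D\ell|\le1/\kappa$. Put $w=U-\ell$ and $\cE=E(1,\ell)+\sigma(1)$. Then, with all integrals taken over $Q^*_{3/4}$ or its time slices,
\begin{gather}
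\sup_t\int\big(|w|^2+|w|^q\big)+\iint\varphi(|Dw|)\le c\,\cE^2,\label{cac}\\
\iint\min\{|w|,2\}^{2+2/n}\le c\,\cE^{2+2/n},\qquad\iint_{\{|w|>2\}}|w|^{m_1}\le c\,\cE^{2+2p/n}.\label{high}
\end{gather}
\end{lemma}

\begin{proof}
Write $\xi=D\ell$ and $\sigma=\sigma(1)$, and put
\[
\bc(z,\eta)=\ba(z,\xi+\eta)-\ba(z,\xi),\qquad R(z)=\ba(x,t,\xi)-\ba(0,t,\xi).
\]
Then
\begin{equation}\label{eqw}
\partial_tw-\Div\bc(z,Dw)=\Div R+f,\qquad|R|\le\sigma .
\end{equation}
For small $\eps$, \eqref{alg} and \eqref{A2} give $\bc\cdot\eta\ge\varphi(|\eta|)/c$ and $|\bc|\le c\varphi(|\eta|)/|\eta|$.

Let $h$ be the weight from \eqref{weight} with $s=q$. It equals $1$ unless $q>2$ and $|w|>1$. If $q>2$, then $p<2$, and \eqref{A1} gives $|\bc(z,\eta)-b(\eta)|\le\eps|\eta|^{p-1}+c$. Using \eqref{weight}, we find in all cases
\[
\bc(z,Dw)\cdot D(hw)\ge h\varphi(|Dw|)/c-c\,h\,\mathbf 1_{\{|w|>1\}} .
\]
We test \eqref{eqw} with $\chi^{\max\{2,p\}}hw$, where $\chi$ is a cut-off function equal to $1$ on $Q_{3/4}$. The cut-off term and the term with $R$ are absorbed by means of
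\[
\frac{\varphi(s)}s\,\tau\le\delta\varphi(s)+c_\delta\varphi(\tau),\qquad\sigma s\le\delta\varphi(s)+c_\delta\sigma^2\quad(\sigma\le\delta/2).
\]
The remaining terms are controlled by
\[
h\big(\varphi(|w|)+|w|^2+\mathbf 1_{\{|w|>1\}}+\sigma^2\big)\le c\psi(|w|)+\sigma^2,\qquad\iint_{Q_1^*}|f|\,h|w|\le c\,\cE^2 .
\]
The last bound is Young's inequality, applied separately where $|f|\le1$ and where $|f|>1$ if $p\ge2$. Letting $k\to\infty$, we obtain
\[
\sup_t\int h|w|^2+\iint h\varphi(|Dw|)\le c\,\cE^2,\qquad h=\max\{1,|w|\}^{q-2}.
\]
This implies \eqref{cac}.

The function $y=\min\{|w|,2\}^2$ satisfies $|Dy|\le c(y+\varphi(|Dw|))$. So \eqref{GN} with $r=s=1$ gives the first inequality in \eqref{high}. For the second take $y=(|w|^{(q-2+p)/p}-1)_+$. Then $|Dy|^p+y^p\le c\,h\varphi(|Dw|)+c\psi(|w|)$, and we apply \eqref{GN} with $s=p$ and $r=pq/(q-2+p)$.
\end{proof}

\begin{lemma}\label{lem:decay}
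For $\kappa\in(0,1]$ there are $\delta,\eps>0$, $c\ge1$ and a dyadic $\theta<1$, depending on $\kappa$, with the following property. If $U$ is an $\eps$-solution, $\ell\in\cL$, $\kappa\le|D\ell|\le1/\kappa$ and $E(1,\ell)\le\delta$, then some $\ell'\in\cL$ satisfies
\[
E(\theta,\ell')\le\tfrac12E(1,\ell)+c\,\sigma(1),\qquad|D\ell'-D\ell|\le c\,E(1,\ell).
\]
\end{lemma}

\begin{proof}
Let $W$ solve $\partial_tW=\Div(Db(\xi)DW)$ in $Q^*_{3/4}$, where $\kappa\le|\xi|\le1/\kappa$. Assume $\int|W|^2\le|Q_1^*|$, and $W=0$ on $\Gamma$ in the boundary case. By the linear theory there is an affine map $\ell_W$, vanishing on $\Gamma$ in the boundary case, with $|D\ell_W|\le c_1$ and $|W-\ell_W|\le c_1r^2$ on $Q_r^*$ for $r\le\frac12$. Here $c_1=c_1(\kappa)\ge1$. Fix a dyadic $\theta\le1/(8c_1)$.

Suppose the lemma fails. Then there are $\frac1k$-solutions $U_k$ and maps $\ell_k$ with $E_k:=E(1,\ell_k)\le\frac1k$ such that
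\begin{equation}\label{contra}
E(\theta,\ell')>\tfrac12E_k+k\sigma_k(1)\quad\text{for all }\ell'\in\cL\text{ with }|D\ell'-D\ell_k|\le c_1E_k .
\end{equation}
The choice $\ell'=\ell_k$ shows that $E_k>0$ and $\sigma_k(1)/E_k\to0$. Put $w_k=U_k-\ell_k$ and $W_k=w_k/E_k$. We may assume $D\ell_k\to\xi$.

By \eqref{cac}, $DW_k$ is bounded in $L^{\min\{2,p\}}(Q^*_{3/4})$. Its part on $\{|Dw_k|\le1\}$ is bounded in $L^2$, and the rest tends to $0$ in $L^1$. By \eqref{alg} and \eqref{A2},
\[
\|\bc_k(\cdot,Dw_k)-Db(D\ell_k)Dw_k\|_{L^1}\le cE_k^2+cE_k/k .
\]
Also $\|R_k\|_{L^1}+\|f_k\|_{L^1}=o(E_k)$. By \eqref{eqw} and the compactness theorem of \cite{Si}, a subsequence of $W_k$ converges in $L^1(Q^*_{3/4})$ to a solution $W$ as above.

By \eqref{high} the functions $|W_k|^2$ are equi-integrable, so the convergence holds in $L^2$. If $m>2$, then \eqref{high} also gives $\iint|w_k|^m=o(E_k^2)$. For $\ell'=\ell_k+E_k\ell_W$ we conclude that
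\[
\limsup_{k\to\infty}E(\theta,\ell')/E_k\le\sqrt2\,c_1\theta<\tfrac12 .
\]
This contradicts \eqref{contra}.
\end{proof}

\begin{proposition}\label{prop:nondeg}
For $\kappa\in(0,\frac12]$ there are $\delta,\eps,\theta,c$, depending on $\kappa$, with the following property. Let $U$ be an $\eps$-solution and let $\ell_0\in\cL$ satisfy $2\kappa\le|D\ell_0|\le\frac1{2\kappa}$ and $E(1,\ell_0)\le\delta$. Then there are $\ell_j\in\cL$ with $\kappa\le|D\ell_j|\le1/\kappa$ such that $E_j:=E(\theta^j,\ell_j)\le1$ and
\begin{equation}\label{iter}
E_{j+1}\le\tfrac12E_j+c\,\sigma(\theta^j),\qquad|D\ell_{j+1}-D\ell_j|\le cE_j .
\end{equation}
In the boundary case, if also $\sigma(r)\le r^\beta$, there are $\alpha=\alpha(\kappa,\beta)>0$ and $\ell\in\cL$ with $|D\ell|\le1/\kappa$ such that
\begin{equation}\label{slice}
\fint_{B_r^+}|U(\cdot,0)-\ell|^2\le c(\kappa,\beta)\,r^{2+2\alpha}\qquad\text{for }r\le\tfrac12 .
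\end{equation}
\end{proposition}

\begin{proof}
As long as Lemma \ref{lem:decay} applies at the scales $\theta^j$, it gives \eqref{iter}, and therefore $\sum E_j\le2\delta+2c\eps$. If $\delta$ and $\eps$ are small, each $E_j$ stays below the threshold of that lemma and $|D\ell_j-D\ell_0|\le\kappa$. So the iteration never stops.

If $\sigma(r)\le r^\beta$, then $E_j\le c\theta^{j\alpha}$ for some $\alpha\le\beta$, and $\ell_j$ converges to some $\ell$ at the same rate. The first term in \eqref{cac}, used at scale $\theta^j$, gives \eqref{slice}.
\end{proof}

\subsection{The degenerate regime}

\begin{lemma}\label{lem:compact}
Let $U_k$ be $\eps_k$-solutions with $\eps_k\to0$, and let $|A_k|$ and $\|U_k\|_{L^m(Q_1^*)}$ be bounded. Then a subsequence converges in $L^m(Q^*_{1/2})$ to a solution $v$ of \eqref{plap}. In the boundary case $v=Ax'$ on $\Gamma$, where $A=\lim A_k$.
\end{lemma}

\begin{proof}
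Apply Lemma \ref{lem:cac} with $\ell=A_kx'+\nu x_n$, $|\nu|=1$. It bounds $U_k$ in $L^{m_1}$ and $DU_k$ in $L^p$ on $Q^*_{3/4}$. Also $f_k\to0$ in $L^{m/(m-1)}$. By \cite{Si} and $m_1>m$, a subsequence converges in $L^m$ to some $v$. We may assume $DU_k\rightharpoonup Dv$ in $L^p$ and $\ba_k(\cdot,DU_k)\rightharpoonup X$ in $L^{p'}$, so that $\partial_tv=\Div X$.

Let $\chi\ge0$ be smooth with compact support in the interior of $Q_{3/4}$. Test the equation for $U_k$ with $\chi(U_k-A_kx')$, and the limit equation with $\chi(v-Ax')$. Since $m\ge\max\{2,p\}$, all terms containing derivatives of $\chi$ converge. With \eqref{A1} we obtain
\[
\iint\chi\,b(DU_k)\cdot DU_k\to\iint\chi\,X\cdot Dv,\qquad b(DU_k)\rightharpoonup X .
\]
Minty's monotonicity argument gives $X=b(Dv)$.
\end{proof}

\begin{lemma}\label{lem:approx}
For $H\ge1$ there is $C_o(H)\ge1$ with the following property. For all $\delta,\theta_1\in(0,1)$ there are $\eps,\theta_o>0$ such that every $\eps$-solution with $|A|\le\eps$ and $\fint_{Q_1^*}|U|^m\le H^m$ admits a dyadic $\theta\in[\theta_o,\theta_1]$ and $\ell\in\cL$ with
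\[
|D\ell|\le C_o,\qquad E(\theta,\ell)\le\delta .
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples $U_k$ for $\eps=\theta_o=1/k$, and let $v$ be a limit given by Lemma \ref{lem:compact}. By Lemma \ref{lem:reflect}, the excess of $v$ is less than $\delta$ for some dyadic $\theta\le\theta_1$ and some $\ell$ with $|D\ell|\le c(H)$. For large $k$ the same is then true for $U_k$ and $\ell+(A_k-A)x'$. With $C_o=c(H)+1$ this is a contradiction.
\end{proof}

\subsection{Concluding the proof}

\begin{proposition}\label{prop:scales}
For $H\ge1$ there are $\eps(H)>0$ and $C(H)$ such that every $\eps$-solution with $A=0$ and $\fint_{Q_1^*}|U|^m\le H^m$ satisfies
\[
\fint_{Q_r^*}|U-c_r|^m\le C^mr^m\qquad\text{for all }r\in(0,1].
\]
Here the $c_r$ are suitable constants, and $c_r=0$ in the boundary case.
\end{proposition}

\begin{proof}
Let $\kappa=\min\{\frac14,\frac1{2C_o}\}$. Take $\delta$ from Proposition \ref{prop:nondeg}, and decrease it so that $\delta^{2/m}\le\frac12$. Apply Lemma \ref{lem:approx} with $\theta_1=\frac12$.

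If $|D\ell|\ge\frac12$, then Proposition \ref{prop:nondeg} applies at scale $\theta$ and gives the bound at all smaller scales. If $|D\ell|<\frac12$, then
\[
\fint_{Q_\theta^*}\Big|\frac{U-\ell(0)}\theta\Big|^m\le\big(\delta^{2/m}+\tfrac12\big)^m\le H^m ,
\]
and we rescale and repeat the argument. The ratio of consecutive radii is bounded below, so the estimate holds for intermediate radii too.
\end{proof}

The next statement is local. It uses the system and the boundary condition only in $Q_{\rho,\lambda}(z_o)$.

\begin{proposition}\label{prop:local}
There are $\eps_*=\eps_*(a,\Omega)>0$ and $c_*\ge1$ such that the following holds for a.e.\ $z_o\in\Omega_T$. If \eqref{small} is satisfied with $\eps'=\eps_*$ and
\begin{equation}\label{start}
\int_{Q_{\rho,\lambda}(z_o)\cap\Omega_T}|u-g|^m\le(\rho\lambda)^m|Q_{\rho,\lambda}|,
\end{equation}
then $|Du(z_o)|\le c_*\lambda$.
\end{proposition}

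\begin{proof}
Let $d=\operatorname{dist}(x_o,\partial\Omega)$ and $d'=\min\{d,\rho/32\}$. We claim that the interior map $U=U_{d',\lambda}$ centred at $z_o$ satisfies $\fint_{Q_1}|U|^m\le H^m$ with $H=H(n,N,p,m)$.

If $d\ge\rho/32$, this follows from \eqref{start}. Otherwise let $x_1\in\partial\Omega$ be a nearest point. By \eqref{start}, the boundary map $U_{\rho/4,\lambda}$ centred at $(x_1,t_o)$ has a universal $L^m$-bound. By Lemma \ref{lem:adm}, Proposition \ref{prop:scales} applies to it if $\eps_*$ is small. Since $B_d(x_o)\subset\Phi(B^+_{4d})$, the estimate at radius $r=16d/\rho$ gives the claim.

After decreasing $\eps_*$, we may apply Proposition \ref{prop:scales} to $U$. Then \eqref{cac}, used at scale $r$ with an affine map of slope $1$, gives $\fint_{Q_{r/2}}|DU|^p\le c$ for all dyadic $r$. If $z_o$ is a Lebesgue point of $Du$, we let $r\to0$ and use $|Dg|\le\lambda$.
\end{proof}

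\begin{proof}[Proof of Theorem \ref{thm:lip}]
Let $w=u-g$. For every $\delta>0$ we have $|a(\eta+Dg)-b(\eta)|\le\delta|\eta|^{p-1}+c_\delta$. Test the equation for $w$ with $hw$, where $s=q$. By \eqref{weight},
\[
\int_\Omega h|w|^2(\cdot,t)+\int_0^t\!\!\int_\Omega h|Dw|^p\le c\int_0^t\!\!\int_\Omega\big(h+|\partial_tg|\,h|w|\big).
\]
If $p\ge2$, then $h=1$ and $\partial_tg\in L^{p'}$, and we use the inequalities of Young and Poincar\'e. If $p<2$, the integrand on the right is at most $c(1+|\partial_tg|^m+h|w|^2)$, and we use Gronwall's lemma and let $k\to\infty$. In both cases $\int_{\Omega_T}|w|^m\le C$.

Fix $\rho$ with $\rho+\mathcal D(4\rho)\le\eps_*$. The right-hand side of \eqref{start} is a multiple of $\lambda^{m+2-p}$, and $m+2-p\ge2$. So \eqref{small} and \eqref{start} hold at every $z_o$ for one large $\lambda$ that depends only on the data. Proposition \ref{prop:local} bounds $Du$. Then $a(Du)$ is bounded too, and the argument for \eqref{osc} gives $u\in C^{0;1,1/2}$.
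\end{proof}

\section{A Liouville theorem in the half-space}

A \emph{global solution} is a solution $v$ of \eqref{plap} in $\R^n_+\times(-\infty,0]$ such that $Dv$ is bounded and $v=Ax'$ on $\Gamma$. In this section constants may depend on $\|Dv\|_\infty$.

\begin{theorem}\label{thm:liouville}
Let $v$ be a global solution.
\begin{itemize}
\item[(i)] If \eqref{S} holds, then $v$ does not depend on $t$.
\item[(ii)] If \eqref{C} holds and $v$ does not depend on $t$, then $v$ is affine.
\end{itemize}
\end{theorem}

\subsection{The difference of two solutions}

\begin{lemma}\label{lem:diff}
Let $s\ge2$ satisfy $|p-2|/p<2\sqrt{s-1}/s$, and put $\bar p=\min\{2,p\}$. Let $v_1,v_2$ be global solutions with the same $A$, on a common time interval. Put $w=v_1-v_2$ and $\mu=\int_0^1|Dv_2+\tau Dw|^{p-2}d\tau$. If $\zeta=e^{-|x|/R}$, or if $\zeta$ is the square of a Lipschitz function of $x$ with compact support, then
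\begin{equation}\label{diff}
\frac d{dt}\int|w|^s\zeta+\frac1c\int\mu|w|^{s-2}|Dw|^2\zeta\le c\int|w|^{s-2+\bar p}|D\zeta|^{\bar p}\zeta^{1-\bar p}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_tw=\Div(\mathbb ADw)$ with $\mathbb A=\int_0^1Db(Dv_2+\tau Dw)\,d\tau$. In operator norm, $\|\mathbb A-\frac p2\mu\,\mathbb I\|\le\frac12|p-2|\mu$.

Decompose $X=Dw=X_1+X_2$ orthogonally, where $X_2=\frac w{|w|}\otimes D|w|$. Then $D(|w|^{s-2}w)=|w|^{s-2}Y$ with $Y=X_1+(s-1)X_2$. An elementary minimization gives $X\cdot Y\ge\frac{2\sqrt{s-1}}s|X||Y|$. Hence
\[
\mathbb AX\cdot Y\ge\frac{p\mu}2\Big(\frac{2\sqrt{s-1}}s-\frac{|p-2|}p\Big)|X||Y|\ge\frac{\mu|X|^2}c .
\]
Test with $|w|^{s-2}w\zeta$, which vanishes on $\Gamma$. The error term is at most $c\int\mu|Dw||w|^{s-1}|D\zeta|$. If $p\ge2$, then $\mu\le c$. If $p<2$, then $\mu\le c|Dw|^{p-2}$. In both cases $\mu|Dw|\le c(\mu|Dw|^2)^{1-1/\bar p}$, and Young's inequality gives \eqref{diff}.
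\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}\,{\rm(i)}]
By \eqref{S}, Lemma \ref{lem:diff} applies with some $s>s_o$. Fix $t_1<t_2\le0$. For large $S$ put $t_0=t_2-S$ and $\vartheta^2=1-(t_2-t_1)/S$, and define
\[
w(x,t)=\vartheta^{-1}v\big(\vartheta x,t_0+\vartheta^2(t-t_0)\big)-v(x,t),\qquad t_0\le t\le t_2 .
\]
The first term is again a solution with boundary values $Ax'$. Since $|v|\le c|x|$ and $Dv$ is bounded, $|w(x,t_0)|\le c|x|/S$. Moreover $w(\cdot,t_2)\to v(\cdot,t_1)-v(\cdot,t_2)$ as $S\to\infty$.

Let $y(t)=\int|w|^se^{-|x|/R}dx$, so that $y(t_0)^{1/s}\le cR^{1+n/s}/S$. It suffices to choose $S=S(R)\to\infty$ such that $y(t_2)\to0$ as $R\to\infty$.

If $p\ge2$, then \eqref{diff} gives $y'\le cR^{-2}y$. With $S=R^2$ we obtain $y(t_2)\le cR^{n-s}\to0$.

If $p<2$, then \eqref{diff} and H\"older's inequality give $y'\le cR^{-p+n(2-p)/s}y^{1-(2-p)/s}$. Therefore
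\[
y(t_2)^{1/s}\le cR^{1+n/s}S^{-1}+cR^{n/s}\big(SR^{-p}\big)^{1/(2-p)} .
\]
For $S=R^\tau$ both terms tend to zero if $1+\frac ns<\tau<p-(2-p)\frac ns$. Such a $\tau$ exists because $s>n\frac{3-p}{p-1}$.
\end{proof}

\subsection{Stationary solutions}
Write $c_n=\frac{2n-1}{n+1}$ and $\|X\|_*^2=\int_{\R^n}|x|^{2-n}|X|^2dx$. The following inequality is of the type found in \cite{Co,K}. We include its proof.

\begin{lemma}\label{lem:cordes}
If $W\in W^{2,2}(\R^n)$ has compact support in $\R^n\setminus\{0\}$, then $\|D^2W\|_*^2\le c_n\|\Delta W\|_*^2$.
\end{lemma}

\begin{proof}
We may assume that $W$ is smooth and scalar. Write $W=r\phi(\log r,x/r)$ with $r=|x|$, and denote the derivative in $\log r$ by a dot. Let $P=-\Delta_{S^{n-1}}-(n-1)$. The eigenvalues of $P$ are $1-n,\,0,\,n+1,\dots$, so $P\ge1-n$ and $P^2\ge(n+1)P$.

We use the identity $|D^2W|^2-|\Delta W|^2=D_{ij}(\delta_{ij}|DW|^2-D_iWD_jW)$ and integrate by parts twice. This gives
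\begin{align*}
\|D^2W\|_*^2-\|\Delta W\|_*^2&=(n-2)\int r^{-n}\big(|DW|^2-n|\partial_rW|^2\big)dx\\
&=(n-2)\int_{\R\times S^{n-1}}\big(\phi P\phi-(n-1)\dot\phi^2\big).
\end{align*}
On the other hand $r\Delta W=\ddot\phi+n\dot\phi-P\phi$, and hence
\[
\|\Delta W\|_*^2=\int_{\R\times S^{n-1}}\big(\ddot\phi^2+n^2\dot\phi^2+2\dot\phi P\dot\phi+(P\phi)^2\big)\ge(n+1)\int_{\R\times S^{n-1}}\phi P\phi .
\]
Since $c_n=1+\frac{n-2}{n+1}$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Let $p-1\le3(n-1)$. Let $H=(H^i)_{i=1}^N$ be symmetric $n\times n$ matrices and let $Q\in\R^{Nn}$ with $|Q|=1$. Put $\xi_j=\sum_{i,k}Q^i_kH^i_{jk}$, and suppose that $\operatorname{tr}H^i=(2-p)(Q\xi)^i$. Then
\[
|H|^2\ge\Big(1+\frac{(p-1)^2}{n-1}\Big)|Q\xi|^2 .
\]
\end{lemma}

\begin{proof}
Put $\tau=\frac{p-1}{n-1}$ and $K^i=(1+\tau)\operatorname{sym}(Q^i\otimes\xi)-\tau(Q\xi)^i\,\mathbb I$. Expanding gives
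\[
|H|^2\ge2H\cdot K-|K|^2=\tfrac12(1+\tau)(3-\tau)|\xi|^2+\big(n\tau^2-\tfrac12(1+\tau)^2\big)|Q\xi|^2 .
\]
Since $\tau\le3$ and $|\xi|\ge|Q\xi|$, the right-hand side is at least $(1+(n-1)\tau^2)|Q\xi|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}\,{\rm(ii)}]
By Lemma \ref{lem:reflect} we may assume $A\ne0$.

\emph{The case $n=2$, $p\ge2$.} For $e\in\Gamma$, apply \eqref{diff} with $s=2$ to the bounded map $w=v(\cdot+e)-Ae-v$. With logarithmic cut-off functions the right-hand side tends to zero. Thus $Dw=0$, and so $w=0$. Hence $v-Ax'$ does not depend on $x'$, and Lemma \ref{lem:reflect} applies.

\emph{The remaining cases.} For $n\ge3$, condition \eqref{C} implies the same condition with $n=3$, and therefore $p<5$. So Lemma \ref{lem:pointwise} is available in all remaining cases.

Let $M=2\|Dv\|_\infty$ and $R>2$. For $0\le\delta<M$ define $f_\delta$ by
\[
f_\delta(0)=0,\qquad f_\delta'(s)=s\min\{\max\{s,\delta\},M\}^{p-2}.
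\]
For $\delta>0$, let $v_\delta$ minimize $\int_{B^+_{4R}}f_\delta(|D\cdot|)$ with the boundary values of $v$. The map $v$ is the unique minimizer for the strictly convex integrand $f_0$, and $|f_\delta-f_0|\le c\delta^p$. Hence $v_\delta\rightharpoonup v$ in $W^{1,2}$ as $\delta\to0$.

The Euler--Lagrange system of $v_\delta$ has a Lipschitz and strongly monotone vector field. Tangential difference quotients, together with the system itself for the normal derivative, give $v_\delta\in W^{2,2}(B^+_{3R})$. Where $\delta<|Dv_\delta|<M$, the system reads
\[
\Delta v_\delta=(2-p)Q\xi,\qquad Q=Dv_\delta/|Dv_\delta|,\quad\xi=D|Dv_\delta| .
\]
Elsewhere $\Delta v_\delta=0$ a.e. Let $w_\delta\in W^{2,2}(B_{3R})$ be the odd extension of $v_\delta-Ax'$. By Lemma \ref{lem:pointwise} and \eqref{C},
\[
\sqrt{c_n}\,|\Delta w_\delta|\le k|D^2w_\delta|\quad\text{a.e., for some }k=k(n,p)<1 .
\]
For $\chi\in C^\infty_c(B_{3R}\setminus\{0\})$, apply Lemma \ref{lem:cordes} to $\chi w_\delta$ and absorb the leading term. This gives
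\[
\|\chi D^2w_\delta\|_*\le c\,\big\||D\chi||Dw_\delta|+|D^2\chi||w_\delta|\big\|_* .
\]
In particular, $w_\delta$ converges strongly in $W^{1,2}_{\rm loc}(B_{3R}\setminus\{0\})$ to the odd extension $w$ of $v-Ax'$, and $w$ satisfies the same inequality.

Choose $\chi=1$ on $B_R\setminus B_1$, supported in $B_{2R}\setminus B_{1/2}$, with $|D^j\chi|\le c|x|^{-j}$ for $j=1,2$. Since $|Dw|\le c$ and $|w|\le c|x|$, the right-hand side is bounded independently of $R$. Consequently
\[
\int_{|x|>1}|x|^{2-n}|D^2w|^2dx<\infty .
\]
This integral is scale invariant. Hence, along a sequence $R\to\infty$, the maps $v(R\,\cdot)/R$ converge locally uniformly to some $\ell\in\cL$, and $|D\ell|\ge|A|>0$. Proposition \ref{prop:nondeg} applies to them with $\sigma=0$ and gives $E_j\le2^{-j}$. So for fixed $r$, the distance in $L^2(B_r^+)$ from $v$ to $\cL$ is $O(R^{-\alpha})$ for some $\alpha>0$. Letting $R\to\infty$ shows that $v\in\cL$.
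\end{proof}

\section{Continuity of the gradient at the lateral boundary}\label{sec:cont}

From now on $a=b$ and \eqref{Hoelder} holds. Then $Dg$ is H\"older continuous in time as well. To see this, compare $Dg(x,\cdot)$ with its weighted mean over a nearby ball of radius $r$ in $\Omega$, and integrate by parts. Over a time interval of length $r^2$ the oscillation is at most $c(\omega(r)+F(r)+F(r)^2)$.

At a lateral point $z_o$ we now use, in place of $g$, the map
\[
\tilde g(x,t):=g(x,t)-Dg(z_o)\Phi^{-1}(x).
\]
It satisfies \eqref{Hoelder} near $x_o$ with a different constant, and $D\tilde g(z_o)=0$. Define $U_{\rho,\lambda}$ by \eqref{rescale} with $\tilde g$. Its values on $\Gamma$ are $A(z_o)y'/\lambda$, where $A(z_o)$ is the tangential part of $Dg(z_o)$.

The proof of Lemma \ref{lem:adm} applies without change and gives the following. For all $\eps,\tau>0$ and $\lambda_o\ge1$ there is $\rho_o>0$ such that, if $t_o\ge\tau$ and
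\begin{equation}\label{range}
\lambda\le\lambda_o,\qquad\rho\le\rho_o(\lambda/\lambda_o)^{2p/\beta},
\end{equation}
then only positive times are involved and $U_{\rho,\lambda}$ is an $\eps$-solution with $\sigma(r)\le r^\beta$.

\subsection{H\"older continuity}

\begin{lemma}\label{lem:approx2}
Assume \eqref{C} and \eqref{S}. Then Lemma \ref{lem:approx} with $H=1$ remains true, with a different $C_o$, if $|A|\le\eps$ is replaced by $|A|\le1$. For time-independent $U$, condition \eqref{C} suffices.
\end{lemma}

\begin{proof}
We argue by contradiction as before. The limit $v$ solves \eqref{plap} in $Q^+_{1/2}$, with $|A|\le1$ and $\int|v|^m\le c$.

Apply Proposition \ref{prop:local} in the half-space, with $g=Ax'$ and $\rho=c_o\min\{1,\lambda^{(p-2)/2}\}$, where $c_o$ is small. The right-hand side of \eqref{start} is a multiple of $\lambda^2$ if $p\ge2$, and of $\lambda^{(mp-n(2-p))/2}$ if $p<2$. Taking $\lambda$ large, we obtain $|Dv|\le c$ in $Q^+_{1/8}$.

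By \eqref{osc} and Lemma \ref{lem:compact}, a subsequence of the maps $2^jv(2^{-j}x,4^{-j}t)$ converges locally uniformly to a global solution. By Theorem \ref{thm:liouville} it is affine. So the excess of $v$ is less than $\delta$ at some dyadic scale $\theta\le\theta_1$, and we conclude as in Lemma \ref{lem:approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hoelder}]
\emph{Step 1: expansion at the boundary.} We show that for each $z_o\in\partial\Omega\times[\tau,T]$ there is an affine map $\ell_o$ such that, for small $r$,
\begin{equation}\label{expansion}
\fint_{\Omega\cap B_r(x_o)}|u(\cdot,t_o)-\ell_o|^2\le cr^{2+2\alpha},
\end{equation}
with constants independent of $z_o$.

By Theorem \ref{thm:lip} we can fix $\lambda_o\ge\max\{1,\|Dg\|_\infty\}$ such that $|U_{\rho,\lambda_o}|\le1$ for all small $\rho$. Take $C_o$ from Lemma \ref{lem:approx2}. Choose a small $\kappa\le\frac1{4C_o}$, then a small $\delta$ admissible in Proposition \ref{prop:nondeg}, and $\theta_1=2^{-2p/\beta}$. These determine $\eps$, $\theta_o$ and $\rho_o$.

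Put $\lambda_j=2^{-j}\lambda_o$. Suppose that $(\rho_j,\lambda_j)$ satisfies \eqref{range}, and that $U_j=U_{\rho_j,\lambda_j}$ satisfies
\begin{equation}\label{induction}
\fint_{Q_1^+}|U_j|^m\le1,\qquad|A(z_o)|\le\lambda_j .
\end{equation}
This is true for $j=0$ with $\rho_0=\rho_o$. Lemma \ref{lem:approx2} provides $\theta$ and $\ell$.

If $|D\ell|\ge2\kappa$, we stop and put $J=j$. Otherwise put $\rho_{j+1}=2^{-p}\theta\rho_j$. Then \eqref{range} persists. The new cylinder is contained in the one of radius $\theta\rho_j$ at level $\lambda_j$, and has comparable measure. Therefore
\[
\fint_{Q_1^+}|U_{j+1}|^m\le c(\delta^2+\kappa^m)\le1,\qquad|A(z_o)|\le2\kappa\lambda_j\le\lambda_{j+1},
\]
provided $\kappa$ and $\delta$ were chosen small. So \eqref{induction} holds for $j+1$.

Since $\rho_{j+1}\ge2^{-p}\theta_o\rho_j$, we have $\lambda_j\le c\rho_j^\alpha$ for small $\alpha>0$. Let $W(y)=(u-\tilde g)(\Phi(y),t_o)$. By \eqref{cac} and \eqref{induction}, every stage that is reached satisfies
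\[
\fint_{B^+_{\rho_j/2}}|W|^2\le c(\lambda_j\rho_j)^2\le c\rho_j^{2+2\alpha}.
\]
If the process never stops, put $\xi=0$. If it stops, \eqref{slice} yields a matrix $\xi$ with $|\xi|\le c\lambda_J$ such that
\[
\fint_{B_r^+}|W-\xi y|^2\le c\lambda_J^2r^2(r/\rho_J)^{2\alpha}\qquad\text{for }r\le\theta\rho_J/2 .
\]
In both cases $\fint_{B_r^+}|W-\xi y|^2\le cr^{2+2\alpha}$ for all $r\le\rho_o/2$. Since $\Phi^{-1}$ and $\tilde g(\cdot,t_o)$ are of class $C^{1,\beta}$, this proves \eqref{expansion}.

\emph{Step 2: conclusion.} Let $x\in\overline\Omega$, $t\ge\tau$, $d=\operatorname{dist}(x,\partial\Omega)$ and $\iota=\alpha/(n+2)$. We estimate
\[
I(r):=\inf_{\ell\text{ affine}}\fint_{\Omega\cap B_r(x)}|u(\cdot,t)-\ell|^2
\]
for small $r$. If $r\le(d/4)^{1+\iota}$, then Theorem \ref{thm:lip} and the rescaled Proposition \ref{prop:DF} give
\[
I(r)\le cr^2(r/d)^{2\alpha_o}\le cr^{2+2\alpha_o\iota/(1+\iota)} .
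\]
Otherwise $B_r(x)$ lies in a ball of radius $R=cr^{1/(1+\iota)}$ centred on $\partial\Omega$, and \eqref{expansion} gives
\[
I(r)\le c(R/r)^nR^{2+2\alpha}\le cr^{2+\alpha/(1+\iota)} .
\]
By Campanato's characterization, $u(\cdot,t)$ is bounded in $C^{1,\alpha'}(\overline\Omega)$ uniformly for $t\in[\tau,T]$, for some $\alpha'>0$. Since $u\in C^{0;1,1/2}$, interpolation gives
\[
|Du(x,t)-Du(x,s)|\le c\big(r^{\alpha'}+|t-s|^{1/2}/r\big)
\]
for all small $r$. Optimizing in $r$ yields H\"older continuity in time.

\emph{The elliptic case.} Testing with $(|u|-k)_+u/|u|$, where $k=\sup|g|$, shows that $u$ is bounded. We regard $u$ as a time-independent solution on $\Omega\times\R$. Proposition \ref{prop:local} bounds $Du$. Steps 1 and 2 then involve only time-independent maps, so \eqref{C} suffices.
\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
The maps $U_{r,1}$ have gradients bounded by a constant $M$ that does not depend on $r$ or on the centre. By Lemma \ref{lem:compact}, applied on larger and larger cylinders, their limits as $r\to0$ solve \eqref{plap} in $\R^n_+\times\R$ and have linear boundary values.

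Fix $\kappa<\min\{\frac12,\frac1{2M}\}$, and take $\delta,\eps$ from Proposition \ref{prop:nondeg}. Let $r_\kappa$ be so small that, at lateral points with $t>\kappa$, each $U_{r,1}$ with $r<r_\kappa$ is an $\eps$-solution with $\sigma(r')\le(r')^\beta$. Call such a point \emph{$\kappa$-flat} if, for some $r<r_\kappa$ and $\ell\in\cL$, the map $U_{r,1}$ satisfies
\begin{equation}\label{flat}
2\kappa<|D\ell|<\tfrac1{2\kappa},\qquad E(1,\ell)<\delta .
\end{equation}
This is an open condition on the centre. By \eqref{slice}, the expansion \eqref{expansion} holds uniformly near a $\kappa$-flat point. By Step 2 above, $Du$ is H\"older continuous in a neighbourhood of that point.

Let $\Sigma_\kappa$ be the set of points $z\in\partial\Omega\times[2\kappa,T-\kappa]$ with $|A(z)|\ge3\kappa$ that are not $\kappa$-flat. Let $\Sigma$ be the union of these sets along a sequence $\kappa\to0$.

\emph{Step 1: points outside $\Sigma$.} It remains to consider points with $A(z_o)=0$. By Lemma \ref{lem:reflect}, every limit of $U_{r,1}$ at $z_o$ has the form $\nu x_n$. If $\nu\neq0$ for one of them, then $z_o$ is $\kappa$-flat for small $\kappa$.

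Otherwise $|u-\tilde g|=o(|x-x_o|+|t-t_o|^{1/2})$. Since $A(z_o)=0$, we have $\tilde g=g$ on the lateral boundary near $x_o$. For any $\lambda>0$ and small $\rho$, Proposition \ref{prop:local} therefore applies with $\tilde g$ at all points close to $z_o$. Thus $\limsup_{z\to z_o}|Du(z)|\le c_*\lambda$, and so $Du\to0$ at $z_o$.

\emph{Step 2: limit solutions.} Let $v$ solve \eqref{plap} in $\R^n_+\times\R$ with $|Dv|\le M$, and with boundary values $Ax'$ where $|A|\ge3\kappa$. Let $S(v)$ be the set of boundary points at which no rescaling of $v$ by a factor $r\le1$ satisfies \eqref{flat}. Put $s=\max\{2,p\}$ and $w_e=v(\cdot+e,\cdot)-Ae-v$ for $e\in\R^{n-1}\times\{0\}$. We claim that there is $\delta_1=\delta_1(M,\kappa)>0$ with
\begin{equation}\label{lower}
\fint_{|e|\le r}\fint_{Q^+_{r,1}(z)}|w_e/r|^s\ge\delta_1\qquad\text{for all }z\in S(v)\text{ and }r\le1 .
\end{equation}
If not, rescaled counterexamples converge to a solution $v_\infty$ such that $v_\infty-A_\infty x'$ does not depend on $x'$ in $Q_1^+$. By Lemma \ref{lem:reflect}, $v_\infty$ satisfies \eqref{flat} at some small scale. This property is stable under uniform convergence, which is a contradiction.

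For $|e|\le r\le1$ we have $|w_e|\le cr$. We use \eqref{diff} with exponent $2$ and $\zeta=e^{-|x|}$, together with $|Dw_e|^s\le c\mu|Dw_e|^2$. On the set $K=B_3^+\times(-9,9)$ this gives $\int_K|Dw_e|^s\le cr^{\bar p}$. Since $w_e=0$ on $\Gamma$, Poincar\'e's inequality in the variable $x_n$ yields
\[
\int_{K\cap\{x_n<r\}}|w_e/r|^s\le cr^{\bar p}.
\]
Put $d_o=n+2-\bar p$. Comparing with \eqref{lower}, we see that a $\theta$-separated subset of $S(v)$ in the closed parabolic unit ball has at most $c_2\theta^{-d_o}$ points, where $c_2=c_2(M,\kappa)$.

\emph{Step 3: the dimension of $\Sigma_\kappa$.} Let $d>d_o$, and fix $\theta<1$ with $c_2\theta^{-d_o}<\theta^{-d}$. We claim that for small $r$ and all $z\in\Sigma_\kappa$, the parabolic ball of radius $r$ about $z$ contains at most $\theta^{-d}$ points of $\Sigma_\kappa$ that are $\theta r$-separated.

Otherwise we rescale along a sequence of counterexamples with $r\to0$ and obtain a solution $v$ as in Step 2. The charts at the rescaled points differ from translations by $o(1)$ in $C^1$, up to rotations of $\Gamma$, and \eqref{flat} is an open condition. So the limits of the separated points belong to $S(v)$. This contradicts Step 2.

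By iteration, $\Sigma_\kappa$ is covered by $c\,\theta^{-jd}$ parabolic balls of radius $c\,\theta^j$, for every $j$. Its dimension is therefore at most $d$. Since $d>d_o$ was arbitrary, $\Sigma$ has dimension at most $d_o$.
\end{proof}

\end{document}
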